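\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\blue}{\mathrm{blue}}

\title{Existence of Hamilton cycles in regular expanders of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $d\geq 3$ and $\varepsilon>0$, and consider a connected $d$-regular graph on $n$ vertices whose eigenvalues other than $\pm d$ are at most $d-\varepsilon$ in absolute value. We show that it has a Hamilton cycle if its girth is at least a large constant times $\sqrt{\log n}$. Short cycles are also allowed if they are far apart. It follows that a random lift of any connected regular graph of degree at least $3$ is Hamiltonian with high probability, which answers a question of Linial. The theorem also applies to the classical Ramanujan graphs, including the cubic ones, and to Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$.
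\end{abstract}

\section{Introduction and main results}

A $2$-factor of a finite simple graph $G=(V,E)$ is a family of disjoint cycles covering $V$. The graph is Hamiltonian if it has a $2$-factor with only one cycle. We call a $d$-regular graph an \emph{$\varepsilon$-expander} if it is connected and every adjacency eigenvalue other than $\pm d$ is at most $d-\varepsilon$ in absolute value. Such a graph may be bipartite.

Krivelevich and Sudakov~\cite{KS} conjectured that a $d$-regular graph is Hamiltonian when all its eigenvalues but the largest are at most $d/C$ in absolute value, for a large constant $C$. After progress in~\cite{GMS}, this was proved by Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS}. Brada\v{c} and Janzer~\cite{BJ} treat much weaker expansion when the degree is at least polylogarithmic. All these results need a large degree. In small degree, Robinson and Wormald~\cite{RW} proved that random regular graphs are Hamiltonian. Their proof is a second moment computation and gives no criterion which can be checked on a given graph.

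The lack of such a criterion is felt even for other random models. A \emph{random $N$-lift} of a graph $G_0$ replaces each vertex by $N$ copies and each edge by an independent uniform perfect matching~\cite{AL}. Linial asked whether random lifts of a connected $d$-regular graph with $d\geq3$ are Hamiltonian with high probability (see~\cite{LWW}). This is known for large complete and complete bipartite graphs~\cite{BCCF}. It is also known for graphs of minimum degree at least $5$ which have two edge-disjoint Hamilton cycles with non-bipartite union~\cite{LWW}. These results cover no base graph of degree $3$ or $4$.

We prove a deterministic criterion which holds in every degree and for every spectral gap.

\begin{theorem}\label{thm:main}
For every $d\geq3$ and $\varepsilon>0$ there are constants $A$ and $n_0$ with the following property. Let $G$ be a $d$-regular $\varepsilon$-expander on $n\geq n_0$ vertices in which every ball of radius $A\sqrt{\log n}$ spans at most one cycle. Then $G$ is Hamiltonian.
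\end{theorem}

The condition on balls holds whenever the girth exceeds $2A\sqrt{\log n}+1$. To our knowledge the theorem is new even for cubic Ramanujan graphs of logarithmic girth. It answers Linial's question in full.

\begin{corollary}\label{cor:lifts}
Let $G_0$ be a connected $d$-regular graph with $d\geq 3$. Then
\[
\lim_{N\to\infty}\P(\text{a random $N$-lift of $G_0$ is Hamiltonian})=1.
\]
\end{corollary}

It also gives cases of the conjecture, going back to a question of Lov\'asz, that connected Cayley graphs are Hamiltonian.

\begin{corollary}\label{cor:cayley}
The following graphs are Hamiltonian.
\begin{enumerate}
\item[(i)] In each fixed degree, all large enough Ramanujan graphs of Lubotzky, Phillips and Sarnak~\cite{LPS} and of Morgenstern~\cite{Mor}.
\item[(ii)] The Cayley graph of $\mathrm{SL}_2(\mathbb F_p)$ with respect to $S\cup S^{-1}$, where $S$ is a fixed finite basis of a non-abelian free subgroup of $\mathrm{SL}_2(\mathbb Z)$ and $p$ is a large enough prime.
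\item[(iii)] With probability tending to $1$ as the order of the group grows, the Cayley graph of a finite simple group of Lie type of bounded rank with respect to two uniform elements and their inverses.
\end{enumerate}
\end{corollary}

The main idea comes from the work of Mi\l{}o\'s and \c{S}eng\"ul~\cite{MS} on the interchange process on the Hamming graph. They explore a cycle of a random permutation step by step and show that it is spread out like the trace of a random walk. This isoperimetric property makes it unlikely that a further transposition splits off a small cycle, so that merging wins, as in Schramm's argument~\cite{Sch}. We carry out this plan with a random $2$-factor in place of the permutation, and with the switching of an alternating cycle in place of a transposition.

\subsection{Heuristics and outline}

We first set aside a long path, the backbone, which carries $n/\mathrm{polylog}(n)$ special edges called ports. Any cycle through a port can be spliced into the backbone. It is then enough to find a $2$-factor which contains this structure and in which every cycle meets it.

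We choose the $2$-factor $F$ at random, with weights for which switching along a random alternating cycle is reversible. The alternating random walk mixes quickly for \emph{every} $F$, because it moves on an orientation of the double cover of $G$. From these two facts we deduce that a cycle of $F$, revealed one vertex at a time, is very close to a Markov chain. It therefore reaches a port after polylogarithmically many steps, and rarely comes near its own past.

A few cycles may still miss the ports. Through each of them we switch a random alternating cycle. This cuts $F$ in many places, and a new cycle may split off if some stretch of $F$ between two ports is cut twice. Good isoperimetry says that this is unlikely. We need it near every cycle, so we prove it with an error probability small enough for a union bound. This is where $\sqrt{\log n}$ appears.

\subsection*{Outline of the paper}
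Section~\ref{sec:prelim} constructs the backbone and the random $2$-factor. Section~\ref{sec:iso} proves the isoperimetric estimate, and Section~\ref{sec:merge} uses it to remove the cycles which miss the backbone. The main results are deduced in Section~\ref{sec:proof}. Section~\ref{sec:open} lists some open questions.

\section{Definitions and preliminary results}\label{sec:prelim}

Throughout, $G$ is as in Theorem~\ref{thm:main}. The constants $c,C>0$ may change from line to line. They depend on $d$ and $\varepsilon$ but not on $A\geq 1$, and $n$ is large in terms of all three. Let $g$ be the largest multiple of $4$ not exceeding $A\sqrt{\log n}$, let $q$ be the smallest odd integer above $\log^2n$, and put
\[
r=\lceil \log^{1/4}n\rceil,\qquad L=q^7 .
\]
We often use that $\log q=o(r)$ and $r=o(g)$.

\subsection{Expansion and short cycles}

A graph is \emph{expanding} if its degrees are at most $C$ and every set $S$ of at most half of its vertices has edge boundary $|\partial S|\geq c|S|$. This property survives the addition of edges, and of vertices within bounded distance of the original graph, as long as the degrees stay bounded.

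The \emph{double cover} of $G$ has vertex set $V\times\{0,1\}$, with $(u,0)$ joined to $(v,1)$ whenever $uv\in E$. It consists of two copies of $G$ if $G$ is bipartite, and is connected otherwise. Each component has second eigenvalue at most $d-\varepsilon$, so it is expanding with constant $h=\varepsilon/2$.

We use two known mixing estimates. The lazy version of a chain stays put with probability $1/2$ at each step.

\begin{enumerate}
\item[(M1)] Suppose that the non-zero transition probabilities of a Markov chain are at least $c$, that its stationary law $\pi$ has $\max\pi\leq C\min\pi$, and that its undirected transition graph is expanding. Then the lazy version satisfies $|P^t(u,v)-\pi(v)|\leq Ce^{-ct}$. This is the conductance bound for non-reversible chains~\cite{Mih,Fill}.
\item[(M2)] Let $t\geq q/10$. From any initial edge, the $t$-th directed edge of the non-backtracking random walk on $G$ is uniform up to a factor $1+O(1/n)$. In the bipartite case, uniformity is among the directed edges allowed by parity. This follows from the block diagonal form of the non-backtracking matrix~\cite[Proposition~3.1]{LP}.
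\end{enumerate}

A cycle of $G$ is \emph{short} if its length is at most $g$.

\begin{lemma}\label{lem:short}
Two vertices are joined by at most two non-backtracking walks of length $g/2$. Distinct short cycles are at distance more than $g$, and at most $2gn2^{-g/2}$ vertices lie on short cycles.
\end{lemma}
\begin{proof}
The walks stay in a ball with at most one cycle. There a non-backtracking walk is determined by its ends, its length and the direction in which it follows the cycle. Two short cycles at distance at most $g$ would lie in one ball of radius $g$. Hence the $g/2$-neighbourhoods of the short cycles are disjoint, and by the first claim each has at least $2^{g/2-1}$ vertices.
\end{proof}

\subsection{The backbone}

The structure below is an absorber, in the spirit of those used for sparse graphs by Montgomery~\cite{Mon}. Embedding paths in expanders by means of random walks goes back to~\cite{BFU}.

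A \emph{junction} consists of a cycle $u_0u_1\dots u_{2q+1}$, called its \emph{rim}, and of disjoint paths of length $q$ joining $u_i$ to $u_{i+q}$ for $2\leq i\leq q$, called its \emph{links}. The edge $u_{2q+1}u_0$ is its \emph{port}. Consider the following pairings of $u_1,\dots,u_{2q}$:
\begin{gather*}
M_0=\{u_1u_2,u_3u_4,\dots,u_{2q-1}u_{2q}\},\qquad M_1=\{u_2u_3,u_4u_5,\dots,u_{2q}u_1\},\\
M_2=\{u_iu_{i+q}:1\leq i\leq q\}.
\end{gather*}
From an odd index, a step of $M_0$ followed by a step of $M_2$ adds $q+1$ modulo $2q$. Since $q$ is odd, $\gcd(q+1,2q)=2$. The same holds for $M_1$ and even indices. Therefore
\begin{equation}\label{eq:ladder}
\text{each of $M_0\cup M_2$ and $M_1\cup M_2$ is a single cycle.}
\end{equation}
In particular $M_0$ and the links form a path from $u_1$ to $u_{q+1}$ through all vertices of the junction except the ends of the port. We call it the \emph{main path} of the junction.

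Let $T_0$ be a single vertex, called its exit. To obtain $T_{k+1}$, join the exit of $T_k$ to the vertex $u_1$ of a new junction by a \emph{connector}, a path of length $q$. The new exit is $u_{q+1}$. These graphs are bipartite.

Let $R\geq3$ be a constant, to be fixed in Lemma~\ref{lem:frac}, and put $\rho=2R+1$. A \emph{copy} of a graph is a homomorphism into $G$ which is injective on the edges at each vertex. A copy is \emph{separated} if its image is at distance more than $\rho$ from all short cycles, and vertices at distance more than $\rho$ have images at distance more than $\rho$.

\begin{lemma}\label{lem:backbone}
There is a separated copy of $T_K$ with $K=\lfloor n/q^5\rfloor$.
\end{lemma}
\begin{proof}
Let $T_k^+$ be $T_k$ with a path of length $q$, the \emph{tail}, attached at its exit. We prove the following for $k\leq K$ by induction. There are a copy of $T_k$ and a further edge $e$ at its exit such that, if the tail is a non-backtracking random walk beginning with $e$, then the resulting copy of $T_k^+$ is separated with probability at least $9/10$.

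Given this for some $k<K$, we extend the copy of $T_k$ to a random copy of $T_{k+1}^+$. Take a uniform copy of the new rim, with $u_0$ on the side required by parity if $G$ is bipartite. At each of $u_1,\dots,u_{2q}$ choose a uniform third edge. Take the links and the connector to be independent uniform non-backtracking walks with the prescribed first and last edges, where the connector begins with $e$. Continue the third edge at $u_{q+1}$ as a random tail. There are $O(q^2)$ new vertices.

By (M2), if we forget $\lceil q/10\rceil$ consecutive interior steps of a link or of the connector, the rest has density $1+O(1/n)$ with respect to two independent non-backtracking random walks from its ends. In the same way, an arc of the rim which omits that many steps has bounded density with respect to a stationary non-backtracking random walk. We consider three bad events.

(a) \emph{The copy of $T_k$ together with the first half of the connector is not separated.} By the induction hypothesis this has probability at most $1/10+o(1)$.

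(b) \emph{Some other new vertex is within distance $\rho$ of a short cycle or of the copy of $T_k$.} Each such vertex takes any given value with probability at most $C/n$. By Lemma~\ref{lem:short} the event has probability at most $Cq^2(g2^{-g/2}+Kq^2/n)=o(1)$.

(c) \emph{No new vertex lies on a short cycle, but two new vertices at distance more than $\rho$ have images within distance $\rho$.} Fix the two vertices. Forget a stretch avoiding them in each link or connector which contains one of them, and keep only the shortest arc of the rim needed to join them. Up to a bounded density, there are then two possibilities. In the first, the images are independent and one of them has point probabilities at most $C/n$. They are then close with probability at most $C/n$. In the second, they are the ends of $t>\rho$ steps of a non-backtracking random walk through new vertices. If $t\leq g-\rho$, closeness would give a short cycle meeting this walk, which is excluded. If $t>g-\rho$, we condition on all but the last $g/2$ steps, and Lemma~\ref{lem:short} bounds the probability by $C2^{-g/2}$. Summing over $O(q^4)$ pairs shows that (c) has probability $o(1)$.

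Outside these events the copy of $T_{k+1}^+$ is separated. By Markov's inequality we can fix everything up to and including the first edge of the tail so that (a) does not occur and the conditional probability of (b) or (c) is at most $1/10$. This completes the induction step. For $k=0$, apply the estimates for (b) and (c) to a stationary walk.
\end{proof}

Near a separated copy, two vertices are joined by at most one non-backtracking walk of length at most $\rho$. So the copy is injective, and it contains every such walk between two of its vertices. We fix the copy from Lemma~\ref{lem:backbone} and call its vertex set $B$ the \emph{backbone}. The connectors and main paths form a single path, the \emph{spine}.

We now define a set $Q\supset B$ and colour some edges red.
\begin{itemize}
\item The spine and the ports are red. At each end of the spine and of each port, one edge leaving $B$ is red.
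\item For each short cycle of length at most $\rho$, we put all its vertices in $Q$. All but one of its edges are red. At each end of the resulting path, one edge leaving the cycle is red.
\item For each other short cycle, we put one of its vertices in $Q$. Two edges at this vertex are red, not both on the cycle.
\end{itemize}
All other edges meeting $Q$ are blue. Each vertex of $Q$ has two red edges, and each short cycle has a blue edge.

By separation and Lemma~\ref{lem:short}, a non-backtracking walk of length at most $\rho$ with both ends in $Q$ stays in $Q$. Call the distance of a vertex from $Q$ its \emph{level}. The vertices of levels $1,\dots,R$ then span disjoint complete $(d-1)$-ary trees, one for each edge leaving $Q$. The \emph{core} is the subgraph induced on the vertices of level at least $3$.

\begin{lemma}\label{lem:frac}
For a suitable $R=R(d,\varepsilon)$ the following hold.
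\begin{enumerate}
\item[(i)] In each component of the double cover of $G$, the part above the core is expanding.
\item[(ii)] There is $x:E\to\{0,1\}\cup[1/d,4/5]$ with $\sum_{e\ni v}x_e=2$ for all $v$, such that $x=1$ on red edges, $x=0$ on blue edges, and $0<x<1$ on all edges meeting the core.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $S$ contain at most half of the vertices of such a part, and let $\partial_*S$ be its boundary within the part. Every other edge of $\partial S$ joins a vertex of $S$ of level $3$ to its parent. The trees below these vertices are disjoint and have at least $R-2$ vertices each. Each of them lies in $S$ or contains an edge of $\partial_*S$. Thus
\[
h|S|\leq 2|\partial_*S|+|S|/(R-2).
\]
For $R\geq 2+2/h$ we get $|\partial_*S|\geq h|S|/4$. Note that this constant does not depend on $R$.

(ii) On a tree whose edge to $Q$ has value $\xi_0\in\{0,1\}$, give the edges between levels $t$ and $t+1$ the value
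\[
\xi_t=\frac{2-\xi_{t-1}}{d-1},\qquad 1\leq t\leq R-1 .
\]
Give all remaining uncoloured edges the value $2/d$. These values lie in $[1/(d-1),3/4]$, except that $\xi_1=1$ when $d=3$ and $\xi_0=0$. The sum at $v$ is $2+b(v)$, where $b$ is supported on level $R$ and $|b|\leq 2^{1-R}$.

Put a supply $b(v)$ at $(v,0)$ and a demand $b(v)$ at $(v,1)$. These balance in each component of the double cover; in the bipartite case this is because the two sides of $G$ have equal size. By (i) and the max-flow min-cut theorem, they are met by a flow above the core of absolute value at most $2^{3-R}/h$ on each edge. Measure the flow from $V\times\{0\}$ to $V\times\{1\}$, and let $z_e$ be its average over the two edges above $e$. Then $\sum_{e\ni v}z_e=b(v)$. Subtracting $z$ gives the required function when $R$ is large.
\end{proof}

An edge is \emph{flexible} if $0<x_e<1$, and a vertex is flexible if it meets a flexible edge. Every flexible vertex is joined to the core by at most two flexible edges. Hence the core, the graph of flexible edges, and the components of their double covers are all expanding.

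Let $H$ be the graph on $V\setminus B$ formed by the edges with $x_e>0$. It contains all flexible edges. By construction,
\begin{equation}\label{eq:H}
\begin{gathered}
\text{$H$ has girth greater than $g$, and any $\rho+5$ consecutive vertices}\\
\text{of a non-backtracking walk in $H$ include a core vertex.}
\end{gathered}
\end{equation}

\subsection{The random $2$-factor and the cyclic random walk}

A $2$-factor is \emph{admissible} if it contains every edge with $x_e=1$ and no edge with $x_e=0$.

\begin{lemma}\label{lem:exists}
An admissible $2$-factor exists.
\end{lemma}
\begin{proof}
It suffices to show that $x$ is a convex combination of $2$-factors. By Edmonds' description of the $2$-factor polytope (see~\cite[Chapter~30]{Schr}), we must check that
\begin{equation}\label{eq:blossom}
\sum_{e\in J}(1-x_e)+\sum_{e\in\partial S\setminus J}x_e\geq1
\end{equation}
for all $S\subset V$ and all $J\subset\partial S$ of odd size. Each flexible edge of $\partial S$ contributes at least $c$, so we may assume that there are at most $C$ of them. By expansion, and after replacing $S$ by its complement if necessary, $S$ has at most $C$ flexible vertices. By~\eqref{eq:H} the flexible edges inside $S$ form a forest.

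Let the values of the flexible edges meeting $S$ vary in $[0,1]$, subject to the sum at each vertex of $S$ being $2$. This system is totally unimodular, so $x$ restricts to a convex combination of its integer solutions. An integer solution uses an even number of edges of $\partial S$, and therefore satisfies~\eqref{eq:blossom}.
\end{proof}

Given an admissible $F$, we call its edges red and all other edges blue. This extends the earlier colouring. The \emph{state} of a vertex is the pair of red edges at it. Put
\[
y_e=|\1_{\{e\in F\}}-x_e|,\qquad D_v=\sum_{e\ni v,\ e\text{ red}}y_e=\sum_{e\ni v,\ e\text{ blue}}y_e .
\]
The two sums agree because $x$ and $F$ both have degree $2$. For flexible edges and vertices these quantities lie in $[c,C]$. From now on $F$ is the random admissible $2$-factor with law
\begin{equation}\label{eq:law}
\P(F)\ \propto\ \prod_{v\text{ flexible}}D_v\prod_{e\text{ flexible}}y_e^{-1}.
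\end{equation}

For a flexible vertex $v$, let $\mu_v$ be the law proportional to $D_v\prod y_e^{-1}$, the product being over the flexible edges at $v$. It is defined on the pairs of edges at $v$ which respect the values $0$ and $1$ of $x$. For any other vertex, let $\mu_v$ be the point mass at its only possible state. The law $\mu_v$ is Sampford's sampling design~\cite{Sam}, and~\eqref{eq:law} combines these laws as in the Bethe approximation (compare~\cite{Von}).

If a state $S'$ is obtained from $S$ by exchanging two flexible edges $e$ and $f$, then
\begin{equation}\label{eq:local}
\mu_v(S)\,\frac{y_ey_f}{D_v}(S)=\mu_v(S')\,\frac{y_ey_f}{D_v}(S').
\end{equation}
Summing over $S\ni e$ and $f\notin S$ gives $\mu_v(e\text{ red})(1-x_e)=\mu_v(e\text{ blue})\,x_e$. Hence $\mu_v(e\text{ red})=x_e$.

\medskip
\noindent\textbf{The alternating random walk.} Fix $F$. This chain lives on pairs consisting of a flexible vertex and a colour. From $(v,\red)$ it crosses a red edge $e=vu$ with probability $y_e/D_v$ and arrives at $(u,\blue)$. From $(v,\blue)$ it does the same with the colours exchanged.

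The weights $D_v$ are stationary, and the transition graph is the double cover of the graph of flexible edges. So (M1) applies in each component, uniformly in $F$. (Expansion of alternating paths is also the main tool in~\cite{LN}.) The time reversal of the chain is the same chain with the colour labels exchanged.

For a walk $\alpha$ along flexible edges of alternating colours, let $p_F(\alpha)$ be the product of its transition probabilities. Reversing $\alpha$ changes this by a bounded factor. If $\Gamma$ is an alternating cycle of flexible edges, then $F\triangle\Gamma$ is admissible and $p_F(\Gamma)=\prod_{e\in\Gamma}y_e/\prod_{v\in\Gamma}D_v$. This cancels all the factors of~\eqref{eq:law} which are changed by the switch, so
\begin{equation}\label{eq:balance}
\P(F)\,p_F(\Gamma)=\P(F\triangle\Gamma)\,p_{F\triangle\Gamma}(\Gamma).
\end{equation}

A \emph{bridge} is the lazy alternating random walk run for $q$ steps and conditioned on both endpoints. A \emph{gap} is an interval of $\lceil q/4\rceil$ steps. By (M1),
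\begin{equation}\label{eq:gap}
\begin{gathered}
\text{outside a given gap, a bridge has density at most $2$ with respect to}\\
\text{two independent lazy alternating random walks run from its two ends.}
\end{gathered}
\end{equation}
Any two given steps lie outside some gap.

\medskip
\noindent\textbf{The cyclic random walk.} This chain does not depend on $F$, and will serve as a model for its cycles. It lives on the directed edges which have $x_e>0$ and at least one end outside $B$. After entering $v\notin B$ along $e$, it leaves along $f\neq e$ with probability $\mu_v(\{e,f\})/x_e$. After entering $B$, it returns along the same edge. The weights $x_e$ are stationary.

\begin{lemma}\label{lem:hit}
From any starting edge, the cyclic random walk avoids $B$ for $L-1$ steps with probability at most $e^{-cq}$.
\end{lemma}
\begin{proof}
We check that the transition graph is expanding. Divide the directed edges into two classes, with $m$ transitions between them. At a core vertex, every incoming edge can be followed by every outgoing edge except its reverse. As $d\geq3$, these transitions connect all $2d$ directed edges at the vertex. So at most $m$ core vertices see both classes.

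The other core vertices fall into two sets, according to the class they see, and no edge joins these sets. Since the core is expanding, one of the sets has size at most $Cm$. Every directed edge is within a bounded number of transitions of an edge at a core vertex. Hence one of the two classes has size at most $Cm$, as required.

The edges entering $B$ have stationary probability at least $cK/n\geq cq^{-5}$. By (M1), the lazy walk enters $B$ in each block of $q$ steps with conditional probability at least $cq^{-5}$. There are at least $q^6/2$ blocks, and removing the laziness only shortens the hitting time.
\end{proof}

\section{Isoperimetric properties of the cycles}\label{sec:iso}

A \emph{piece} of $F$ is a component of the graph obtained from $F$ by deleting $B$. It is either a path with both ends attached to $B$, or a cycle. In the second case we call it a \emph{free cycle}. In this section we show that every free cycle has an edge from which alternating walks are unlikely to meet a piece twice, or to meet a piece that is also reached from a free cycle by another route.

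\subsection*{Heuristics of the section}
Suppose that we have revealed $F$ along a walk and arrive at a vertex $v$, with nothing revealed in the region ahead. Two possible states of $v$ are related by switching an alternating cycle through $v$, and almost all such cycles avoid the revealed set. By~\eqref{eq:balance}, the state of $v$ then has law close to $\mu_v$.

So an exploration of $F$ keeps making random choices. To return to its past it must make order $g$ prescribed choices in a row, which has probability $e^{-cg}$. A cycle offers order $g$ starting points. The probability that many of them are bad is $e^{-cg^2}$, which is smaller than $1/n$ when $A$ is large.

\bigskip

We start with the one-step estimate. Let $e$ be an edge at $v$. We say that $(v,e)$ is \emph{clear of} a set $W$ if $v\notin W$ and no non-backtracking walk in $H$ of length at most $r$, leaving $v$ by an edge other than $e$, meets $W$.

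\begin{lemma}\label{lem:step}
Let $|W|\leq q^8$, let $e$ join $v\notin B$ to $W$, and suppose that $(v,e)$ is clear of $W$. Condition on any states of the vertices of $W$ which have positive probability. Then $v$ has state $S$ with probability
\[
\big(1+O(e^{-cr})\big)\,\mu_v(S\mid\text{the colour of }e).
\]
\end{lemma}
\begin{proof}
Let $\mathcal F_S$ be the set of admissible $2$-factors with the given states on $W$ and the state $S$ at $v$. Any two states with the given colour of $e$ are related by at most two exchanges of flexible edges other than $e$. It therefore suffices to compare $S$ with the state $S'$ obtained by exchanging a red edge $f=va$ and a blue edge $f'=vb$.

Fix $F\in\mathcal F_S$, and let $M(F)$ be the total stationary weight of the component of $(v,\red)$. It has order $n$. Consider the closed alternating walks $\Gamma$ which leave $v$ by $f$ and return by $f'$. Give $\Gamma$ the weight $\omega(\Gamma)p_F(\Gamma)$, where $\omega(\Gamma)$ is the probability that a $\mathrm{Binomial}(q,1/2)$ variable equals $|\Gamma|-2$. With $P$ denoting the lazy alternating random walk, (M1) shows that the total weight is
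\[
\frac{y_f}{D_v}\,P^q\big((a,\blue),(b,\blue)\big)\,\frac{y_{f'}}{D_b}
=\frac{1+O(1/n)}{M(F)}\cdot\frac{y_fy_{f'}}{D_v}.
\]
The normalised weights describe a bridge from $(a,\blue)$ to $(b,\blue)$, closed up by $f'$ and $f$.

We claim that this closed walk is a cycle avoiding $W$, except with probability $O(e^{-cr})$. To bound an event concerning one or two given times, we use~\eqref{eq:gap} to replace the bridge by two independent walks which continue $f$ and $f'$ away from $v$. Together they form a non-backtracking walk in $H$. Neither meets $W$ before time $r$, because $(v,e)$ is clear of $W$. At any later time, each is in $W$ with probability at most $C|W|e^{-cr}$, by (M1).

By~\eqref{eq:H}, two separate visits to one vertex are more than $g$ moves apart. If both belong to the same walk, the Markov property and (M1) bound the probability by $Ce^{-cg}$. Otherwise one of the walks has made at least $g/2-1$ steps, and we get the same bound by conditioning on the other. The total is at most $Cq^9e^{-cr}+Cq^2e^{-cg}$, which proves the claim.

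Let $\mathcal C(F)$ be the set of alternating cycles of flexible edges which contain $f$ and $f'$ and avoid $W$. We have shown that
\[
\sum_{F\in\mathcal F_S}\sum_{\Gamma\in\mathcal C(F)}M(F)\,\omega(\Gamma)\,\P(F)\,p_F(\Gamma)
=\big(1+O(e^{-cr})\big)\,\P(\mathcal F_S)\,\frac{y_fy_{f'}}{D_v}(S).
\]
The same holds for $S'$. The map $(F,\Gamma)\mapsto(F\triangle\Gamma,\Gamma)$ is a bijection between the terms of the two sums. It preserves $\omega(\Gamma)\P(F)p_F(\Gamma)$ by~\eqref{eq:balance}, and in each non-zero term it changes $M(F)$ by a factor $1+O(q/n)$. Comparing with~\eqref{eq:local} gives
\[
\frac{\P(\mathcal F_S)}{\mu_v(S)}=\big(1+O(e^{-cr})\big)\frac{\P(\mathcal F_{S'})}{\mu_v(S')},
\]
and the lemma follows.
\end{proof}

Next we define our measure of isoperimetry. A \emph{program} is a list of at most four \emph{legs}. Each leg has a type, red or alternating, and a length between $1$ and $2L$. There are at most $q^{29}$ programs.

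Given $F$, a program and a vertex $a\notin B$, the \emph{probe} is the following random walk from $a$. The first edge of each leg is uniform among the $d$ edges at the current vertex. In a red leg this edge must be red, and the probe then follows $F$. In an alternating leg it must be flexible, and the probe then continues as the non-lazy alternating random walk. In addition, the very first edge must be blue, the probe must not backtrack, and it must not enter $B$. It is killed when it attempts a step which breaks one of these rules. Thus a probe is a non-backtracking walk in $H$.

A probe \emph{fails} if it visits a vertex twice or makes $L$ steps in one red leg. Failing does not kill it. We put
\[
\iota_F(a)=\sum_{\text{programs}}\P(\text{the probe from $a$ fails}\mid F).
\]

\begin{lemma}\label{lem:moment}
Let $J$ be a path in $H$ with $g/4$ vertices, and let $a_1,\dots,a_m$ be distinct vertices of $J$. Then
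\[
\E\Big[\1_{\{J\subset F\}}\prod_{i=1}^m\iota_F(a_i)\Big]\leq e^{-cgm}.
\]
\end{lemma}
\begin{proof}
Fix a program for each $a_i$, and let the probes be independent given $F$. Since $q^{29}=e^{o(g)}$, it suffices to show that the probability that $J\subset F$ and all probes fail is at most $e^{-cgm}$.

Reveal the states on $J$ and assume that $J\subset F$. Then run the probes one after another, revealing the state of each vertex on arrival. Let $W$ be the current set of revealed vertices, so that $|W|\leq q^8$ throughout. Let $s=\lfloor c_1g\rfloor$, with $c_1\leq1/4$ to be chosen, and let $U$ be the set of vertices within distance $s$ of $J$ in $H$. When a probe arrives at $v$ along $e$ at its $t$-th step, we \emph{stop} it, without revealing $v$, if
\begin{enumerate}
\item[(a)] $t>s$ and $v\in U$, or
\item[(b)] $(v,e)$ is not clear of $W$.
\end{enumerate}
By (b), Lemma~\ref{lem:step} applies to every vertex which a probe reveals. A failing probe is either stopped, or makes $L$ steps in a red leg without being stopped. We bound the probabilities of these events given the history of the earlier probes.

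By Lemma~\ref{lem:step}, the transition probabilities within a red leg are at most $1+O(e^{-cr})$ times those of the cyclic random walk. As $Le^{-cr}=o(1)$, Lemma~\ref{lem:hit} shows that the second event has probability at most $Ce^{-cq}$.

On revealing a core vertex, a probe leaves it by any specified edge $f$ with probability at most $1-c$. At the start of a leg this is clear. Within a leg $f$ must have a specified colour, and by Lemma~\ref{lem:step} and $d\geq3$ it has the other colour with probability at least $c$. There is one exception, when $d=3$ and the incoming edge is blue. In that case the alternating walk itself chooses between two flexible red edges.

By~\eqref{eq:H}, a non-backtracking walk in $H$ of length $j\leq g/2$ is determined by its ends, and a positive proportion of its vertices are in the core. So for some $c_0>0$, every vertex $w$ and every $j\leq\min(t,g/2)$,
\begin{equation}\label{eq:point}
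\P(\text{the stopped probe arrives at $w$ at step $t$}\mid\text{history up to step }t-j)\leq Ce^{-c_0j}.
\end{equation}
Choose $c_1$ so that $d^s\leq e^{c_0g/4}$.

The first edge of a probe is blue, so it is not in $J$. If (a) occurs at step $t$, then $H$ has a cycle of length at most $t+s+g/4$, which forces $t>g/2$. By~\eqref{eq:point} with $j=g/2$, the probability that (a) ever occurs is at most
\[
CL|U|e^{-c_0g/2}\leq CLg\,e^{-c_0g/4}.
\]

Next, (b) cannot occur in the first $s-r$ steps. To see this, consider the non-backtracking walks in $H$ of length at most $s$ which start on $J$ with an edge outside $J$. By~\eqref{eq:H} they have distinct endpoints, none of them on $J$. By rule (a), earlier probes revealed vertices of $U$ only along such walks from their own starting points.

Suppose finally that (b) occurs at a step $t>s-r$ because of a vertex $w\in W$. Then $w$ was revealed before the present probe began, or, by~\eqref{eq:H}, more than $g-r$ steps earlier. In both cases $w$ is known at step $t-\lfloor s/2\rfloor$, and the probe arrives within distance $r$ of it. By~\eqref{eq:point}, the probability that (b) ever occurs is at most
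\[
CLq^8d^{r+1}e^{-c_0s/2}.
\]

The three bounds add up to at most $e^{-cg}$. Multiplying over the $m$ probes proves the lemma.
\end{proof}

We say that $F$ has \emph{good isoperimetry} if every free cycle contains a flexible edge $ab$ with $\iota_F(a)\leq q^{-2}$ and $\iota_F(b)\leq q^{-2}$.

\begin{lemma}\label{lem:good}
If $A=A(d,\varepsilon)$ is large enough, then $F$ has good isoperimetry with probability $1-o(1)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:H}, every free cycle contains a path $J$ with $g/4$ vertices, and $J$ contains $m=\lceil cg\rceil$ disjoint flexible edges. If the cycle violates the definition, then $m$ vertices of $J$ have $\iota_F>q^{-2}$. There are at most $n(2d)^{g/4}$ choices of $J$ and of these vertices. By Lemma~\ref{lem:moment} and Markov's inequality, the probability of a violation is at most
\[
n(2d)^{g/4}\big(q^2e^{-cg}\big)^m\leq ne^{-c'g^2},
\]
where $c'>0$ depends only on $d$ and $\varepsilon$. This tends to zero when $c'A^2>1$.
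\end{proof}

\section{Merging cycles under good isoperimetry}\label{sec:merge}

In this section $F$ is a fixed admissible $2$-factor with good isoperimetry, and we write $p=p_F$. We will remove all its free cycles at once. To make the switches compatible we use a form of the local lemma, proved by the counting argument of Rosenfeld and of Wanless and Wood~\cite{Ros,WW}.

\begin{lemma}\label{lem:lll}
Let $(X_i)$ be finitely many independent random variables. For each pair $i\neq j$ let $E_{ij}=E_{ji}$ be an event determined by $X_i$ and $X_j$. If $\sum_{j\neq i}\P(E_{ij})\leq1/4$ for every $i$, then with positive probability no $E_{ij}$ occurs.
\end{lemma}
\begin{proof}
Let $\theta(I)$ be the probability that no $E_{ij}$ with $i,j\in I$ occurs. We show by induction on $|I|$ that $\theta(I)\geq\theta(I\setminus\{i\})/2$ for $i\in I$. By independence and the induction hypothesis,
\[
\theta(I)\geq\theta(I\setminus\{i\})-\sum_{j\in I\setminus\{i\}}\P(E_{ij})\,\theta(I\setminus\{i,j\})\geq\Big(1-2\cdot\frac14\Big)\theta(I\setminus\{i\}).\qedhere
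\]
\end{proof}

For each free cycle $Z$, choose an edge $a_Zb_Z$ as in the definition of good isoperimetry. We call its ends \emph{roots}. A piece is \emph{small} if it is a path with at most $2L$ vertices. An alternating walk \emph{enters} a piece when one of its blue steps ends there. An \emph{arm} is an alternating walk along at most $q$ flexible edges which starts at a root, and whose first and last edges are blue.

For a root $b$ we define two sums.
\begin{itemize}
\item $\Sigma_1(b)$ is the sum of $p(\alpha)$ over the arms $\alpha$ from $b$ whose final piece is not small or was entered by $\alpha$ before.
\item $\Sigma_2(b)$ is the sum of $p(\alpha)p(\beta)$ over the arms $\alpha$ from $b$ and $\beta$ from any root which end in the same small piece and have different last directed edges.
\end{itemize}

\begin{lemma}\label{lem:sums}
For every root $b$ we have $\Sigma_1(b)+\Sigma_2(b)\leq Cq^{-2}$.
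\end{lemma}
\begin{proof}
Take an arm $\alpha$ counted in $\Sigma_1(b)$. If its final piece is not small, extend it by $L$ red steps in that piece, going round repeatedly if the piece is a cycle. Otherwise extend it by a red path, possibly empty, to a vertex which it has already visited. In both cases we obtain a failing trajectory of a probe from $b$, of probability at least $d^{-2}p(\alpha)$.

Take a pair $(\alpha,\beta)$ counted in $\Sigma_2(b)$. Follow $\alpha$, then the red path to the end of $\beta$, then $\beta$ in reverse, and finally $L$ steps round the free cycle on which $\beta$ starts. This walk does not backtrack, even if the red path is empty, because the last edges of the arms differ. It is a failing trajectory of a probe from $b$, of probability at least $c\,p(\alpha)p(\beta)$.

The program and the trajectory determine $\alpha$ in the first construction, and $(\alpha,\beta)$ in the second. Hence both sums are at most $C\iota_F(b)$.
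\end{proof}

\begin{lemma}\label{lem:merge}
There is an admissible $2$-factor in which every cycle meets $B$.
\end{lemma}
\begin{proof}
We begin with an observation. Suppose that two alternating walks, along at most $q$ flexible edges each, start with blue edges from different roots. Suppose also that they enter only small pieces, and that some piece is entered by both. Then they have initial segments $\alpha,\beta$ which form a pair counted in $\Sigma_2$.

Indeed, let $\alpha$ be the shortest arm of the first walk which ends in a piece entered by the second, and let $\beta$ be an arm of the second which ends there. Suppose that they have the same last directed edge, starting at $z$. If $z$ is on a free cycle, then it is the root of both walks. If not, both walks entered the piece of $z$ earlier. Either case is a contradiction.

Now, independently for each free cycle $Z$, let $X_Z$ be the closed alternating walk formed by the red edge $a_Zb_Z$ and a bridge from $(b_Z,\blue)$ to $(a_Z,\red)$. Call $X_Z$ a \emph{repair} if the red steps of the bridge lie in distinct small pieces. Since pieces are disjoint, a repair is a cycle.

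If $X_Z$ is not a repair, then one or two of its red steps show this, and they lie outside some gap. For each of the at most $q$ gaps, we use~\eqref{eq:gap} to pass to independent walks from $(b_Z,\blue)$ and $(a_Z,\blue)$. Either one of these walks begins with an arm counted in $\Sigma_1$, or the observation applies to them. A walk begins with a given arm $\alpha$ with probability at most $p(\alpha)$. By Lemma~\ref{lem:sums},
\begin{equation}\label{eq:repair}
\P(X_Z\text{ is not a repair})\leq Cq\cdot q^{-2}\leq\tfrac12 .
\end{equation}

For $Z\neq Z'$, let $E_{ZZ'}$ be the event that $X_Z$ and $X_{Z'}$ are repairs which meet a common piece. That piece must be small. In each bridge, the red step in it lies outside the initial gap or outside the final gap. So it is reached from one of the two roots without crossing that gap. Apply~\eqref{eq:gap} and the observation to these parts of the bridges. As $\Sigma_2$ includes a sum over the second root, we get
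\[
\sum_{Z'\neq Z}\P(E_{ZZ'})\leq C\big(\Sigma_2(a_Z)+\Sigma_2(b_Z)\big)\leq Cq^{-2}.
\]
By~\eqref{eq:repair}, conditioning every $X_Z$ to be a repair multiplies this bound by at most $4$. Lemma~\ref{lem:lll} now gives one repair for each free cycle such that no two of them meet the same piece.

Switch $F$ along all these repairs. The result is admissible. Each piece which is a path loses at most one edge, so all its vertices remain connected to $B$. Each free cycle loses exactly one edge, and the path which remains is joined by new edges to vertices of small pieces. Thus every vertex is connected to $B$ in the new $2$-factor.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and its corollaries}\label{sec:proof}

\subsection{The Hamilton cycle}
Choose $A$ as in Lemma~\ref{lem:good}. Then an admissible $2$-factor with good isoperimetry exists, and Lemma~\ref{lem:merge} gives an admissible $2$-factor in which every cycle meets $B$. One cycle $Z_0$ contains the spine. Every other cycle contains a port, and we select one port on each.

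Let $Z$ be one of these cycles, and switch along the rim of the junction of its selected port. This removes the port and $M_0$, and adds the edges $u_0u_1,u_2u_3,\dots,u_{2q}u_{2q+1}$. The links, together with the part of $Z_0$ outside the main path, join $u_1,\dots,u_{2q}$ according to $M_2$. The new edges, together with the remainder of $Z$, join them according to $M_1$. By~\eqref{eq:ladder} we obtain a single cycle on the vertices of $Z_0$ and $Z$.

This cycle still contains the main paths of all other junctions, and the remaining cycles are unchanged. We may therefore repeat the operation for each selected port. At the end only one cycle is left. \qed

\subsection{Random lifts and Cayley graphs}

\begin{proof}[Proof of Corollary~\ref{cor:lifts}]
The spectrum of the lift consists of the spectrum of $G_0$ and of new eigenvalues. With high probability the new eigenvalues are at most $2\sqrt{d-1}+o(1)$ in absolute value~\cite{BC}. Since $2\sqrt{d-1}<d$, the lift is an $\varepsilon$-expander for some $\varepsilon=\varepsilon(G_0)>0$.

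Expose a ball of radius $A\sqrt{\log n}$ one edge at a time. There are $N^{o(1)}$ edges to expose, and each leads to a vertex already seen with conditional probability at most $N^{-1+o(1)}$. So the ball spans two cycles with probability at most $N^{-2+o(1)}$. After a union bound over the $O(N)$ centres, Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cayley}]
In each case the graphs are $\varepsilon$-expanders of fixed degree and girth at least $c\log n$, with $c$ and $\varepsilon$ depending on the family. For (i), both properties are proved in~\cite{LPS,Mor}. For (ii), the girth bound is due to Margulis~\cite{Mar} and the spectral gap to Bourgain and Gamburd~\cite{BG}. For (iii), they hold with high probability by~\cite{GHSSV} and~\cite{BGGT} respectively. In (ii) and (iii) the groups have no subgroup of index $2$, so a gap at $d$ implies a gap at $-d$~\cite[Appendix~E]{BGGT}.
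\end{proof}

\section{Open questions and discussion}\label{sec:open}

We used the full strength of the assumption on short cycles in the union bound of Lemma~\ref{lem:good}. With a smaller girth, some free cycles may lie in regions of poor isoperimetry, and these regions would have to be treated first. We do not know how to do this, but we expect that the girth need not grow at all.

\begin{conjecture}
For every $d\geq3$ and $\varepsilon>0$ there is $g_0$ such that every $d$-regular $\varepsilon$-expander of girth at least $g_0$ is Hamiltonian.
\end{conjecture}

Our definition of an expander excludes graphs which are very close to bipartite without being bipartite. For them the alternating random walk can mix slowly. It would be interesting to know whether a bound on the second largest eigenvalue is enough.

Finally, our proof gives no useful lower bound on the proportion of $2$-factors which are Hamilton cycles, because it prescribes the backbone. For random regular graphs this proportion is at least an inverse polynomial in $n$~\cite{FJMRW}. We expect the same for all graphs in Theorem~\ref{thm:main}.

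\end{document}
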